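\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{section}

\begin{document}

\title{The inverse deformation problem for absolute Galois groups}
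\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the completion of a finitely generated commutative ring at a maximal ideal of odd residue characteristic; for instance, $A$ can be any finite local ring of odd order. We construct a field $K$ and an absolutely irreducible representation of its absolute Galois group $G_K$ whose universal deformation ring is $A$. The group $G_K$ is topologically finitely generated, and the image of the universal deformation contains $SL_n(A)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a topologically finitely generated profinite group and $k$ a finite field of characteristic $p$. Mazur \cite{mazur} showed that the deformations of an absolutely irreducible representation $\overline\rho:G\to GL_n(k)$ are classified by a complete local Noetherian ring. Flach asked whether this ring is always a complete intersection. Bleher and Chinburg \cite{BC} found that it is not, and with de Smit \cite{BCdS} they posed the \emph{inverse deformation problem}: which rings occur? Manoharmayum \cite{manoharmayum} realised quotients of the Witt ring $W(k)$ by means of his structure theorem for subgroups of $GL_n$ with large residual image. Dorobisz \cite{dorobisz}, and independently Eardley and Manoharmayum \cite{EM}, then realised every complete local Noetherian ring $A$ with finite residue field by taking $G=SL_n(A)$.

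The groups $SL_n(A)$ are not absolute Galois groups, and there were reasons to expect a different answer for the absolute Galois group $G_K$ of a field $K$. Kummer theory forces every two-dimensional representation of $G_K$ over $k$ to lift to $W(k)/p^2$, whatever $K$ is \cite{khare}. If $K$ is a $p$-adic field, then in every dimension the deformation rings are complete intersections, flat over $W(k)$ \cite{BIP}.

We show here that, over general fields, every algebraic singularity occurs. Call a ring \emph{algebraic} if it is the completion of a finitely generated commutative $\Z$-algebra at a maximal ideal. Finite local rings are algebraic, and so are the non-zero quotients of $W(k)[[t_1,\dots,t_d]]$ by polynomials with integer coefficients.

\begin{mainthm}
Let $A$ be an algebraic ring whose residue field $k$ has odd characteristic $p$. For every sufficiently large $n$ prime to $p$, there are a field $K$ of characteristic $0$ and a continuous representation $\rho:G_K\to GL_n(A)$ such that:
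\begin{itemize}
\item $G_K$ is topologically finitely generated;
\item the image of $\rho$ contains $SL_n(A)$, so that $\overline\rho:=\rho\bmod\m_A$ is absolutely irreducible;
\item $A$ is the universal deformation ring of $\overline\rho$, and $\rho$ is the universal deformation.
\end{itemize}
\end{mainthm}

No condition is imposed on the deformations, and the ring obtained is $A$ itself, with no additional power series variables. The theorem does not cover $p=2$ or rings that are not algebraic; see Remark \ref{limits}.

One consequence concerns the lifting of Galois representations. Given a finite local ring $A$ of odd order, there is an absolutely irreducible Galois representation, over a field finitely generated over $\Q$, which lifts to a ring $B$ exactly when there is a morphism $A\to B$. In particular, for each $m\geq1$ there is one which lifts to $B$ exactly when $p^mB=0$. (See Remark \ref{application}.)

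The following conventions apply throughout. The prime $p$ is odd. Homomorphisms of profinite groups are continuous, and finite generation of such groups is meant topologically. We write $\C$ for the category of Artinian local rings with residue field $k$; morphisms of local rings induce the identity on $k$. A \emph{deformation} to $B\in\C$ of an object over $k$ is a lift to $B$, taken up to isomorphisms that reduce to the identity. An object over $A$ is \emph{universal} if, for every $B\in\C$, base change gives a bijection from $\Hom(A,B)$ to the set of deformations of its reduction to $B$. We use this term for reducible representations too.

Section 2 constructs fields whose Galois groups have certain prescribed quotients. In section 3 we encode $A$ in a configuration of points and lines, the configuration in a system of commuting operators, and the operators in a universal but reducible Galois representation. The main difficulty is to do this without creating extra parameters. The operators come from tame inertia, so certain linear substitutions among them always give deformations, and these must turn out to be trivial. The module of subsection \ref{section module} is designed for this. Section 4 enlarges the Galois group until the residual image is large, while keeping the deformation ring fixed.

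The closest earlier results for absolute Galois groups are those of Merkurjev and Scavia \cite{MS1,MS2}, who determined the pairs $(n,k)$ for which some Galois representation fails to lift modulo $p^2$. See also De Clercq \cite{declercq} for the relation of that problem to commuting matrices. For the Galois groups of maximal unramified extensions of number fields, Iorga \cite{iorga} realised the local rings that map onto $\Z_5$ or $\Z_7$ with finite kernel.

The use of points and lines to produce arbitrary singularities goes back to von Staudt and Mn\"ev \cite{mnev}. It underlies the universality theorems of Kapovich and Millson \cite{KM} and Vakil's Murphy's law \cite{vakil}, a form of which was proved for Hilbert schemes of points by Jelisiejew \cite{jelisiejew}. The pro-$p$ groups that we use are right-angled Artin groups of elementary type. Their occurrence in Galois theory is known (see \cite{koenigsmann,SZ}), but we need an equivariant statement, which we prove directly.

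\section{Galois groups with prescribed quotients}

All fields in this section have characteristic $0$, and $\chi_K:G_K\to\Z_p^\times$ denotes the cyclotomic character. Our first result is a variant of Noether's construction of generic extensions.

\begin{proposition}\label{enlarge}
Let $K$ be a field with $G_K$ finitely generated, and let $\phi:G_K\to H$ be a homomorphism to a finitely generated profinite group. Then there are a field $K'$ with $G_{K'}$ finitely generated, an embedding of $G_K$ in $G_{K'}$, and a surjection $\psi:G_{K'}\to H$ extending $\phi$, such that
\begin{equation}\label{minimal}
\text{no proper closed subgroup of $G_{K'}$ containing $G_K$ maps onto $H$.}
\end{equation}
If $\theta:H\to\{\pm1\}$ is a character with $\theta\phi=\chi_K\neq1$, we can also arrange that $\theta\psi=\chi_{K'}$.
\end{proposition}

\begin{proof}
Let $S$ be the disjoint union of the sets $H/U$, for $U$ open and normal in $H$. It is countable. Regard its elements as indeterminates and put $\Omega:=\overline K(S)$. The group $H\times G_K$ acts on $\Omega$ faithfully and with open stabilisers, so $\Omega$ is Galois over the fixed field $E$, with group $H\times G_K$. Let $\psi:G_E\to H$ be the first component of the surjection $G_E\to H\times G_K$. The character $\chi_E$ is $\chi_K$ composed with the second component.

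The graph $\Gamma\subseteq H\times G_K$ of $\phi$ acts semilinearly on the $\overline K$-span of each $H/U$. By Hilbert's Theorem 90 each span has a basis fixed by $\Gamma$. The union $\{\xi_1,\xi_2,\dots\}$ of these bases is algebraically independent over $\overline K$ and generates $\Omega$, so $\Omega^\Gamma=K(\xi_1,\xi_2,\dots)$. Set
\[
K_0:=K,\qquad K_i:=\bigcup_{m\geq1}K_{i-1}((\xi_i^{1/m})),\qquad K_\infty:=\bigcup_iK_i.
\]
By Puiseux's theorem each restriction map $G_{K_i}\to G_{K_{i-1}}$ is an isomorphism. Hence so is the composite $G_{K_\infty}\to G_{\Omega^\Gamma}\to\Gamma\cong G_K$. This embeds $G_K$ in $G_{\Omega^\Gamma}\subseteq G_E$ in such a way that $\psi$ extends $\phi$.

Put $G':=G_E$ if no $\theta$ is given, and $G':=\{g\in G_E:\theta\psi(g)=\chi_E(g)\}$ otherwise. In both cases $G'$ contains $G_K$ and maps onto $H$; in the second case this is because $\chi_K$ takes both values $\pm1$. By compactness and Zorn's lemma, there is a closed subgroup of $G'$ which is minimal subject to containing $G_K$ and mapping onto $H$. Let $K'$ be its fixed field. By minimality, $G_{K'}$ is generated by $G_K$ and lifts of finitely many generators of $H$.
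\end{proof}

For the rest of this section, fix a finite group $\Delta=\Delta'\times\{\pm1\}$ of order prime to $p$, and let $\theta:\Delta\to\{\pm1\}$ be the projection. Write $\Z_p(\theta)$ for $\Z_p$ with $\Delta$ acting through $\theta$. We call a finitely generated pro-$p$ group $P$ with an action of $\Delta$ \emph{realisable} if there are a field $K$ with $G_K$ finitely generated and a surjection
\[
\phi:G_K\to P\rtimes\Delta
\]
such that $\theta\phi=\chi_K$ and $\ker\phi$ has no quotient of order $p$. The last condition means that every homomorphism from $\ker\phi$ to a pro-$p$ group is trivial.

\begin{proposition}\label{realisable}
\mbox{}
\begin{enumerate}[(i)]
\item The trivial group is realisable.
\item If $P$ is realisable and $F$ is a finitely generated free pro-$p$ group with an action of $\Delta$, then the free pro-$p$ product $F*P$ is realisable.
\item If $P$ is realisable, then so is $\Z_p(\theta)\times P$.
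\end{enumerate}
\end{proposition}

\begin{proof}
We prove (i) and (ii) together. For (i), put $H:=\Delta$, $H_0:=\{\pm1\}$ and $K:=\R$, and let $\phi:G_\R\to H_0$ be the isomorphism. For (ii), put $H:=(F*P)\rtimes\Delta$ and $H_0:=P\rtimes\Delta$, and let $\phi:G_K\to H_0$ realise $P$. Proposition \ref{enlarge} gives $\psi:G_{K'}\to H$ with $\theta\psi=\chi_{K'}$.

Let $N:=\ker\psi$, and let $N/N_0$ be its maximal pro-$p$ quotient. Then $N_0$ is normal in $G_{K'}$ and has no quotient of order $p$, so it suffices to show that $N=N_0$. Since $\ker\phi\subseteq N_0$, the image of $G_K$ defines a splitting $\sigma_0$ over $H_0$ of the extension
\[
1\to N/N_0\to G_{K'}/N_0\to H\to1.
\]
If $\sigma_0$ extends to a splitting $\sigma$ over $H$, then \eqref{minimal}, applied to the inverse image of $\sigma(H)$, gives $N=N_0$.

In case (i), the Schur--Zassenhaus theorem gives a splitting over $H$, and shows that a conjugate of it by an element of $N/N_0$ extends $\sigma_0$. In case (ii), the group $F\rtimes\Delta$ has $p$-cohomological dimension at most $1$, so there is a splitting $\sigma_1$ over it \cite[I.3.4]{serre}. By Schur--Zassenhaus we may conjugate $\sigma_1$ so that it agrees with $\sigma_0$ on $\Delta$. The two splittings then combine to a splitting over $H$.

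For (iii), recall that $G_{K((t))}=\widehat\Z(1)\rtimes G_K$. Since $\chi_K=\theta\phi$, this group maps onto $(\Z_p(\theta)\times P)\rtimes\Delta$, compatibly with the cyclotomic character. The kernel is an extension of $\ker\phi$ by a profinite group of order prime to $p$, and so has no quotient of order $p$.
\end{proof}

\section{Universal reducible representations}

The goal of this section is the following form of the main theorem, in which nothing is required of the image.

\begin{theorem}\label{reducible}
Let $A$ be an algebraic ring of odd residue characteristic $p$. For every sufficiently large $n$ there are a field $K$ of characteristic $0$ and a universal representation $G_K\to GL_n(A)$. Moreover, $G_K$ is finitely generated and has no quotient of order $p$.
\end{theorem}

Free modules will have finite rank, and \emph{summand} means direct summand. Over a local ring, a map of free modules which is injective modulo the maximal ideal is a split injection, and an inclusion between two summands of equal rank is an equality. We use these facts without comment.

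\subsection{Diagrams of commuting operators}

Fix a finite totally ordered set $\Sigma$, whose elements we call \emph{variables}. Fix also a finite directed graph without multiple arrows or oriented cycles, in which every arrow $\alpha$ has a \emph{level} $\lambda(\alpha)\in\Sigma$. A \emph{diagram} over a local ring $B$ consists of:
\begin{itemize}
\item for each vertex $s$, a $\Z/2$-graded free $B$-module $M_s=M_s^+\oplus M_s^-$, on which the variables act as commuting odd endomorphisms;
\item for each arrow $\alpha:s\to t$, an even map $M_s\to M_t$ which commutes with all the variables $z\leq\lambda(\alpha)$.
\end{itemize}
If $M_s$ is purely even or purely odd, then the variables necessarily act on it as $0$. The condition on an arrow $\alpha$ leaving $s$ then says that its image is killed by all $z\leq\lambda(\alpha)$.

\begin{proposition}\label{diagram to Galois}
Let $(M_s)$ be a universal diagram over $A$ on whose reduction the variables act nilpotently. Then the conclusion of Theorem \ref{reducible} holds for every $n\geq2\sum_s\rank M_s$.
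\end{proposition}

\begin{proof}
We first choose a group $\Delta$ whose representations label the vertices and arrows. The group $\Delta_0:=\F_{p^2}^\times\rtimes\Gal(\F_{p^2}/\F_p)$ has order prime to $p$, so its representation on $\F_{p^2}\cong\F_p^2$ lifts to a representation $\tau$ on $\Z_p^2$. A generator $\zeta$ of $\F_{p^2}^\times$ acts on $\tau/p$ with distinct eigenvalues $\zeta,\zeta^p$. The two eigenlines are interchanged by Frobenius, and $\zeta^{-1}\notin\{\zeta,\zeta^p\}$. Thus $\tau/p$ is absolutely irreducible and not self-dual.

Let $\Delta'$ be a product of copies of $\Delta_0$ indexed by the vertices, let $\tau_s$ be the representation $\tau$ of the factor indexed by $s$, and put $\Delta:=\Delta'\times\{\pm1\}$. For an arrow $\alpha:s\to t$, put $L_\alpha:=\Hom(\tau_s,\tau_t)$, with $\{\pm1\}$ acting trivially.

For each variable $z$, choose a free pro-$p$ group $F_z$ with an action of $\Delta$ such that
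\[
F_z^{\mathrm{ab}}\cong\bigoplus_{\lambda(\alpha)=z}L_\alpha .
\]
Such an action exists by Schur--Zassenhaus, because $\Aut(F_z)\to\Aut(F_z^{\mathrm{ab}})$ is onto with pro-$p$ kernel. If $I$ is the augmentation ideal of $\Z_p[[F_z]]$, then an equivariant section of $I\to I/I^2=F_z^{\mathrm{ab}}$ identifies $\Z_p[[F_z]]$, equivariantly, with the completed tensor algebra on $F_z^{\mathrm{ab}}$.

Let $C_z$ be a copy of $\Z_p(\theta)$, written multiplicatively with generator $c_z$. As $p$ is odd, $\Z_p[[C_z]]$ is the power series ring in $c_z-c_z^{-1}$. We denote this element by $z$ as well; $\Delta$ acts on it through $\theta$.

Starting from the largest variable, define
\[
P_z:=C_z\times(F_z*P_{z'}),
\]
where $z'$ is the successor of $z$, and $P_{z'}$ is trivial if there is none. Let $P$ be the group obtained for the smallest variable. By Proposition \ref{realisable} it is realised by some $\phi:G_K\to P\rtimes\Delta$. None of the groups $C_z$, $F_z$ has a non-trivial $\Delta$-invariant homomorphism to $\Z/p$. Hence $P\rtimes\Delta$, and therefore $G_K$, has no quotient of order $p$.

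Let $B\in\C$ and let $\M$ be a free $B$-module with an action of $\Delta$. Extending this action to $P\rtimes\Delta$ is the same as giving
\begin{enumerate}[(a)]
\item for each variable, an element $z\in\End_B(\M)$ with $\delta z\delta^{-1}=\theta(\delta)z$ for all $\delta\in\Delta$, and
\item for each arrow, a $\Delta$-equivariant $\Z_p$-linear map $L_\alpha\to\End_B(\M)$,
\end{enumerate}
such that the variables commute with each other, $z$ commutes with the image of $L_\alpha$ whenever $z\leq\lambda(\alpha)$, and all these operators generate a nilpotent non-unital ring $\mathfrak n$. Indeed, an action of $P$ gives such data, because the augmentation ideal of a pro-$p$ group acts nilpotently on a finite module of $p$-power order. Conversely, the data give equivariant homomorphisms from the $C_z$ and $F_z$ to the finite $p$-group $1+\mathfrak n$, and these combine to a homomorphism on $P$.

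Put $e:=n-2\sum_s\rank M_s$. Given graded free $B$-modules $N_s$, consider
\begin{equation}\label{total module}
\M=B^e\oplus\bigoplus_s\tau_s\otimes_{\Z_p}N_s,
\end{equation}
where $\Delta$ acts trivially on $B^e$ and $-1\in\Delta$ acts as $\pm1$ on $\tau_s\otimes N_s^\pm$. By Schur's lemma, an operator as in (a) is zero on $B^e$ and amounts to an odd endomorphism of each $N_s$.

For an arrow $\alpha:s\to t$, the $\Delta'$-module $L_\alpha/p$ is absolutely irreducible. It occurs in no block of $\End_B(\M)$ other than $\Hom(\tau_s,\tau_t)\otimes\Hom_B(N_s,N_t)$. For the block with $s$ and $t$ interchanged, this is because $\tau/p$ is not self-dual. On every remaining block, one of the factors of $\Delta'$ indexed by $s$ and $t$ acts trivially. So a map as in (b) amounts to an even map $N_s\to N_t$. The commutation conditions say precisely that $(N_s)$ is a diagram.

If this diagram lifts the reduction of $(M_s)$, then nilpotence is automatic. It can be checked modulo $\m_B$, where it holds because the variables are commuting nilpotent operators and the graph has no oriented cycles.

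Applying this to the Artinian quotients of $A$, we obtain from $(M_s)$ a representation $\rho:P\rtimes\Delta\to GL_n(A)$. Since $|\Delta|$ is prime to $p$, every lift $\M$ of $\overline\rho$ to $B$ has the form \eqref{total module}, with $N_s=\Hom_{\Delta'}(\tau_s,\M)$. Hence the deformations of $\overline\rho$ are in natural bijection with those of the reduced diagram, and $\rho$ is universal.

Finally, any lift of $\overline\rho\phi$ to $B$ maps $\ker\phi$ into the $p$-group $\ker(GL_n(B)\to GL_n(k))$, and so factors through $\phi$. Therefore $\rho\phi$ is universal too.
\end{proof}

\subsection{A module that records subspaces}\label{section module}

Fix $r\geq1$, and take the variables to be
\[
x_{2r}<x_{2r-1}<\dots<x_0<y_1<\dots<y_r.
\]
Over a local ring $B$, let $X$ and $Y$ be the free modules on the $x_i$ and the $y_j$ respectively. Let $Y_j$ be the span of $y_1,\dots,y_j$, with $Y_0=0$.

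Suppose that $V$ is a free $B$-module and $U=(U_1,\dots,U_r)$ is an arbitrary family of summands of $V$. We turn this family into a chain of summands $J_0\subseteq J_1\subseteq\dots\subseteq J_{2r}$ of $Y\otimes V$ by setting
\begin{equation}\label{J}
J_0:=0,\qquad J_{2a-1}:=Y_{a-1}\otimes V,\qquad J_{2a}:=(Y_{a-1}\otimes V)\oplus(y_a\otimes U_a)
\end{equation}
for $1\leq a\leq r$. Note that $J_1=0$ as well.

Let $M(V,U)$ be the quotient of $\Sym(X\oplus Y)\otimes V$ by the terms of degree at least $3$, by $\Sym^2X\otimes V$, and by all the $x_iJ_i$. It is a free $B$-module, graded by the parity of the degree. Its odd part is $(X\oplus Y)\otimes V$ and its even part is $V\oplus T$, where
\begin{equation}\label{T}
T:=(\Sym^2Y\otimes V)\oplus\bigoplus_{i=0}^{2r}x_i\otimes\big((Y\otimes V)/J_i\big).
\end{equation}
The submodule $T$ consists of the even elements killed by all the variables.

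For a variable $z$, let $Z_z$ be the set of odd elements killed by all variables $z'\leq z$. Since the $J_i$ increase with $i$, we have
\begin{equation}\label{Zx}
Z_{x_i}=(X\otimes V)\oplus J_i.
\end{equation}
An element of $Z_{y_j}$ lies in $Z_{x_0}=X\otimes V$, and $\sum_ix_i\otimes w_i$ is killed by $y_h$ exactly when $y_h\otimes w_i\in J_i$ for all $i$. Therefore
\begin{equation}\label{Zy}
Z_{y_j}=(x_{2j}\otimes U_j)\oplus\bigoplus_{i>2j}x_i\otimes V.
\end{equation}
Thus $T$ and all the $Z_z$ are summands, and their formation commutes with base change. The next lemma shows that this property singles out the modules $M(V,U)$ among all lifts.

\begin{lemma}\label{rigidity}
Let $\overline M=M(\overline V,\overline U)$ be as above over $k$, with subspaces $\overline T$ and $\overline Z_z$. Let $B\in\C$, and let $M$ be a graded free $B$-module, with commuting odd actions of the variables, that lifts $\overline M$. Suppose that:
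\begin{itemize}
\item $\overline T$ lifts to a summand $T$ of $M^+$ killed by all the variables;
\item each $\overline Z_z$ lifts to a summand $Z_z$ of $M^-$ killed by all $z'\leq z$.
\end{itemize}
Then there are a lift $(V,U)$ of $(\overline V,\overline U)$ and an isomorphism $M(V,U)\to M$ reducing to the identity. Under it, $T$ and the $Z_z$ correspond to the submodules \eqref{T}--\eqref{Zy}.
\end{lemma}

\begin{proof}
Choose a summand $V$ of $M^+$ lifting $\overline V$. By Nakayama's lemma, $M^+=V\oplus T$, the module $M$ is generated by $V$ under the action of the variables, and multiplication gives an isomorphism $(X\oplus Y)\otimes V\to M^-$. We treat the last map as an identification.

\emph{Step 1: monomials of degree $3$ kill $V$.} Let $z,z'$ be variables and $v\in V$. Choose a variable $z''\neq z$, and let $v_1$ and $v_2$ be the components in $V$ of $zz'v$ and $z''z'v$. Since $T$ is killed by all the variables,
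\[
z''\otimes v_1=z''zz'v=zz''z'v=z\otimes v_2.
\]
Hence $v_1=0$. So $zz'V\subseteq T$, which proves the assertion.

\emph{Step 2: the kernels of the $x_i$.} Consider the map
\[
\bigoplus_{i=0}^{2r}M^-/Z_{x_i}\to M^+,\qquad(w_i)\mapsto\sum_ix_iw_i.
\]
By \eqref{T} and \eqref{Zx} it is injective modulo $\m_B$, so it is injective. Thus $Z_{x_i}$ is the whole kernel of $x_i$ on $M^-$, and the sum $\sum_ix_iM^-$ is direct. As $x_{i+1}<x_i$, it follows that $Z_{x_i}\subseteq Z_{x_{i+1}}$. Comparing ranks gives $Z_{x_0}=Z_{x_1}$.

For $i\neq j$ and $v\in V$ we have $x_ix_jv\in x_iM^-\cap x_jM^-=0$. Given $j$, take $i\in\{0,1\}$ different from $j$. Then $x_j\otimes v\in Z_{x_i}=Z_{x_0}$. So $X\otimes V\subseteq Z_{x_0}$, and equality holds because the ranks agree. Consequently $\Sym^2X$ kills $V$, and
\[
Z_{x_i}=(X\otimes V)\oplus J_i
\]
for a chain of summands $0=J_0=J_1\subseteq J_2\subseteq\dots\subseteq J_{2r}$ of $Y\otimes V$, which lifts the chain \eqref{J} over $k$.

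\emph{Step 3: the $J_i$ have the form \eqref{J}.} Let $1\leq j<r$. Since $x_0<y_j$, we have $Z_{y_j}\subseteq Z_{x_0}=X\otimes V$. If $w=\sum_ix_i\otimes w_i$ lies in $Z_{y_j}$ and $h\leq j$, then
\[
0=y_hw=\sum_ix_i(y_h\otimes w_i).
\]
By Step 2 each term vanishes, so $y_h\otimes w_i\in J_i$ for all $i$. The map $Z_{y_j}\to V$, $w\mapsto w_{2j+1}$, is onto by \eqref{Zy} and Nakayama's lemma. Hence $Y_j\otimes V\subseteq J_{2j+1}$, and again equality holds.

For every $1\leq a\leq r$ we now have $J_{2a-1}=Y_{a-1}\otimes V\subseteq J_{2a}\subseteq Y_a\otimes V$. So $J_{2a}=(Y_{a-1}\otimes V)\oplus(y_a\otimes U_a)$ for a summand $U_a$ of $V$ lifting $\overline U_a$.

We have verified all the defining relations of $M(V,U)$ in $M$. The resulting surjection $M(V,U)\to M$ reduces to the identity, so it is an isomorphism. The given summands $T$ and $Z_z$ are contained in the corresponding summands of $M(V,U)$ and have the same ranks, so they coincide with them.
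\end{proof}

\subsection{Points and lines}

Fix a finite set $\mathcal P$ and a subset $\mathcal I\subseteq\mathcal P\times\{1,\dots,r\}$. A \emph{configuration} over a local ring $B$ is a free module $V$ of rank $3$, together with summands $U_1,\dots,U_r$ of rank $2$ (the lines) and summands $D_b$, $b\in\mathcal P$, of rank $1$ (the points), such that $D_b\subseteq U_a$ whenever $(b,a)\in\mathcal I$. Further incidences are allowed, and points or lines with different labels may coincide.

To a configuration we attach a diagram. One vertex carries $M:=M(V,U)$. Every other vertex is the source of a single arrow, which is an inclusion, as listed below. Here $z$ runs through the variables, $b$ through $\mathcal P$, and $(b,a)$ through $\mathcal I$.
\[
\begin{array}{l|c|c}
\text{source}&\text{target}&\text{level}\\ \hline
T&M&y_r\\
Z_z&M&z\\
M_b:=(D_b\oplus T)\oplus\big((X\oplus Y)\otimes D_b\big)&M&y_r\\
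T_b:=T&M_b&y_r\\
Z_{b,a}:=(X\oplus Y_a)\otimes D_b&M_b&x_{2a}
\end{array}
\]
The submodule $M_b$ of $M$ is stable under all the variables, and the other sources are purely even or purely odd. The last arrow has the stated level because $D_b\subseteq U_a$ gives $Y_a\otimes D_b\subseteq J_{2a}$. The construction commutes with base change.

\begin{proposition}\label{configuration to diagram}
For $B\in\C$, this construction is a bijection from the deformations to $B$ of a configuration over $k$ to the deformations to $B$ of its diagram.
\end{proposition}

\begin{proof}
A configuration is recovered functorially from its diagram. Indeed $V=M^+/T$ and $D_b=M_b^+/T$, while $U_a$ is the kernel of $x_{2a}y_a:M^+/T\to M^+$. This proves injectivity.

Now take any lift of the diagram to $B$. Its arrows are split injections, so we may regard every module in it as a summand of the one lifting $\overline M$. By Lemma \ref{rigidity}, we may assume that the latter is some $M(V,U)$, with $T$ and the $Z_z$ given by \eqref{T}--\eqref{Zy}.

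The summand $T_b$ is even and killed by all the variables, so $T_b=T$. Thus $M_b^+$ contains $T$, and $M_b^+=D_b\oplus T$ for a summand $D_b$ of $V$ of rank $1$. Since $M_b$ is stable under the variables, $M_b^-$ contains $(X\oplus Y)\otimes D_b$, and so equals it.

Let $(b,a)\in\mathcal I$. The summand $Z_{b,a}$ lies in $M_b^-$. It also lies in $Z_{x_{2a}}$, which is contained in $(X\oplus Y_a)\otimes V$. Hence it is contained in $(X\oplus Y_a)\otimes D_b$, and so equals it. In particular $y_a\otimes D_b\subseteq J_{2a}$, which says that $D_b\subseteq U_a$. So $V$, the $U_a$ and the $D_b$ form a configuration, and our diagram is the one attached to it.
\end{proof}

The next lemma is von Staudt's construction. We include the proof because we need it over every finite field and with no auxiliary parameters.

\begin{lemma}\label{staudt}
Over every algebraic ring $A$ there is a universal configuration.
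\end{lemma}

\begin{proof}
Write $A$ as a completion of a finitely generated ring $A_0$. By introducing generators for $-1$ and for intermediate sums and products, we can present $A_0$ by generators $u_0,\dots,u_d$, the relations $u_0=0$ and $u_1=1$, and finitely many relations of the form
\begin{equation}\label{relation}
u_l=u_iu_j+u_h.
\end{equation}
For $B\in\C$, the set $\Hom(A,B)$ is then the set of solutions of these equations in $B$ that lift the given solution in $k$.

Take $V=A^3$, and write $(\xi,\eta)$ for the point $[\xi:\eta:1]$. We build the configuration in stages, giving each new point or line a new label and recording in $\mathcal I$ the incidences used to define it.
\begin{enumerate}[(1)]
\item Take the four points $(0,0)$, $(1,1)$, $[1:0:0]$ and $[0:1:0]$. Join the first two by the diagonal, and the last two by the line at infinity.
\item For $i\geq2$, take the point $(u_i,u_i)$ on the diagonal.
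\item For $i\geq0$, join $(u_i,u_i)$ to $[1:0:0]$ and to $[0:1:0]$. Intersect the vertical lines with the horizontal ones to obtain all the points $(u_i,u_j)$.
\item For each relation \eqref{relation}, join $(0,0)$ to $(1,u_i)$, intersect this line with the line at infinity, and join the resulting point to $(0,u_h)$. This gives the line $\eta=u_i\xi+u_h$.
\item For each relation \eqref{relation}, record that $(u_j,u_l)$ lies on that line.
\end{enumerate}

Consider a lift to $B\in\C$ of the reduction of this configuration. No three of the four points in (1) are collinear over $k$. So there is a basis lifting the standard one, unique up to a scalar, in which they have the coordinates listed in (1). The points in (2) are then $(u_i',u_i')$ for elements $u_i'\in B$ lifting the residues of the $u_i$.

Every join or intersection above involves two objects with distinct reductions, so it exists over $B$ and is unique. Hence the $u_i'$ determine the rest of the lift, and they are constrained only by (5). That constraint says that the $u_i'$ satisfy the relations \eqref{relation}. So the deformations to $B$ correspond bijectively to $\Hom(A,B)$.
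\end{proof}

\subsection{Proof of Theorem \ref{reducible}}

By Lemma \ref{staudt} there is a universal configuration over $A$. Its diagram is universal by Proposition \ref{configuration to diagram}, and any product of three variables acts on it as $0$. Proposition \ref{diagram to Galois} now gives the theorem.\qed

\section{Proof of the main theorem}

We use the following two results on special linear groups. The first is \cite[Lemma 3.3]{manoharmayum}. The second is contained in \cite[Theorem 1]{dorobisz} and in the main theorem of \cite{EM}.

\begin{theorem}\label{known}
Let $A$ be a complete local Noetherian ring with finite residue field $k$ of odd characteristic $p$, and let $n\geq3$.
\begin{enumerate}[(i)]
\item If $p\nmid n$, then the $n\times n$ matrices of trace $0$ over $k$ form a simple $\F_p[SL_n(k)]$-module.
\item The inclusion $SL_n(A)\to GL_n(A)$ is universal.
\end{enumerate}
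\end{theorem}

Now let $A$ be algebraic, and let $n\geq3$ be prime to $p$ and large enough for Theorem \ref{reducible}. Let $\rho_1:G_1\to GL_n(A)$ be the universal representation of an absolute Galois group given by that theorem, and put
\[
H:=SL_n(A)\,\rho_1(G_1).
\]
Since $G_1$ has no quotient of order $p$, the character $\det\rho_1$ takes values in the Teichm\"uller lifts of $k^\times$. Thus $SL_n(A)$ has finite index prime to $p$ in $H$.

The group $SL_n(A)$ is generated by elementary matrices. By the commutator relations between them, it is topologically generated by those whose off-diagonal entry belongs to a finite set containing $1$ and generating a dense subring of $A$. So $H$ is finitely generated.

Apply Proposition \ref{enlarge} to $\rho_1:G_1\to H$. We obtain a field $K$ of characteristic $0$, with $G_K$ finitely generated and containing $G_1$, and a surjection $\rho:G_K\to H$ extending $\rho_1$, such that no proper closed subgroup containing $G_1$ maps onto $H$. It remains to show that $\rho$ is universal. Write $\ad\overline\rho$ for the $n\times n$ matrices over $k$ with the conjugation action.

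\begin{claim}\label{restriction}
The restriction map $H^1(G_K,\ad\overline\rho)\to H^1(G_1,\ad\overline\rho)$ is injective.
\end{claim}

The theorem follows quickly from this. Let $\rho_R:G_K\to GL_n(R)$ be the universal deformation of $\overline\rho$, which exists by \cite{mazur}. The deformation $\rho$ is induced by a morphism $\pi:R\to A$. Since $\rho_1$ is universal, the restriction of $\rho_R$ to $G_1$ defines a morphism $\iota:A\to R$, and $\pi\iota$ is the identity of $A$.

The map $\Hom(R,k[\epsilon])\to\Hom(A,k[\epsilon])$ induced by $\iota$, where $\epsilon^2=0$, is the restriction map of the claim. As it is injective, $\iota$ is surjective. Hence $\iota$ and $\pi$ are inverse isomorphisms, and $\rho$ is universal.

\begin{proof}[Proof of Claim \ref{restriction}]
A class in the kernel is represented by a cocycle $c$ that vanishes on $G_1$. We first show that $c$ vanishes on $\ker\rho$.

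Since $p\nmid n$, the module $\ad\overline\rho$ is the direct sum of the trace $0$ matrices and the scalars. By Theorem \ref{known}(i), it is therefore a direct sum of simple $\F_p[H]$-modules. Let $c'$ be the component of $c$ in one of these, say $L$. The restriction of $c'$ to $\ker\rho$ is an equivariant homomorphism, so its image is $0$ or $L$.

Suppose that it is $L$. Then
\[
G':=\{g\in G_K:c'(g)=0\}
\]
is a proper closed subgroup containing $G_1$. Given $g\in G_K$, choose $h\in\ker\rho$ with $c'(h)=-c'(g)$; then $hg\in G'$. So $G'$ maps onto $H$, contrary to the choice of $K$.

Thus $c$ is inflated from a cocycle on $H$, which we also call $c$. A morphism $f:A\to k[\epsilon]$ gives a representation $H\to GL_n(k[\epsilon])$, and hence a cocycle $c_f$ on $H$. By Theorem \ref{known}(ii), we can choose $f$ so that $c$ and $c_f$ have the same class on $SL_n(A)$. As this subgroup has index prime to $p$, they have the same class on $H$.

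Pulling back to $G_1$, we find that $f\circ\rho_1$ is the trivial deformation. Since $\rho_1$ is universal, $f$ must be the composite $A\to k\to k[\epsilon]$. So $c_f=0$, and the class of $c$ is zero.
\end{proof}

\begin{remark}\label{limits}
Some lower bound on $n$ is necessary: by \cite{khare}, the ring $A=k$ cannot occur for $n=2$. This contrasts with the case of arbitrary profinite groups \cite{dorobisz}. Our bound depends on a presentation of $A$.

The construction starts from finitely many equations over $\Z$, so it produces only countably many rings. We do not know whether a complete local Noetherian ring that is not algebraic can be a universal deformation ring of an absolute Galois group.

The hypothesis that $p$ is odd allows complex conjugation to provide the $\Z/2$-grading of section 3. A different idea would be needed for $p=2$. Indeed, if $K$ contains a primitive $p$-th root of unity and $\overline\rho$ has universal deformation ring $k$, then twisting by characters shows that $K^\times=K^{\times p}$. This excludes the discrete valuations introduced in Proposition \ref{realisable}(iii).
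\end{remark}

\begin{remark}\label{application}
The field $K$ has infinite transcendence degree, but the consequences for lifting descend to finitely generated fields. Suppose that $A$ is finite, so that $\rho$ factors through a finite group $\Gal(L/K)$. There are a subfield $K_0\subseteq K$, finitely generated over $\Q$, and a Galois extension $L_0/K_0$ with $L\cong L_0\otimes_{K_0}K$. So $\rho$ is the pullback of a representation $\rho_0:G_{K_0}\to GL_n(A)$ with the same image.

Let $B$ be a complete local Noetherian ring with residue field $k$. A morphism $A\to B$ gives a lift of $\overline\rho_0$ to $B$. Conversely, a lift of $\overline\rho_0$ to $B$ pulls back to a lift of $\overline\rho$, and so gives a morphism $A\to B$ by the main theorem.

Thus the absolutely irreducible representation $\overline\rho_0$ lifts to $B$ if and only if $\Hom(A,B)\neq\emptyset$. For $A=W(k)/p^m$ this says that $\overline\rho_0$ lifts modulo $p^m$, but to no such ring $B$ in which $p^m\neq0$, however ramified.
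\end{remark}

\end{document}
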